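\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\ah}{\bar{\mathbf a}}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Wh}{W_{\mathsf{hom}}}
\newcommand{\uh}{u_{\mathsf{hom}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\nn}{\langle\nu\rangle}

\begin{document}

\title[Nonconvex stochastic homogenization]{Ellipticity and optimal corrector estimates in stochastic homogenization of nonconvex energies at small strain}
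\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a quantitative homogenization theory for global minimizers of nonconvex random integral functionals, including energies of nonlinear elasticity, at small but fixed strain. The medium has finite range of dependence and carries a weak Gaussian eigenstrain and eigenstress. In every dimension $d\ge2$ we prove that the homogenized energy is $C^2$ and strongly elliptic near the well, that the stress in a representative volume of size $L$ converges at the optimal rate $L^{-d/2}$, and that the correctors obey the optimal bounds of the linear theory. We also obtain a homogenization error $\varepsilon^\gamma$ for any $\gamma<d/(d+2)$. Earlier results of this kind, for periodic composites and random laminates, required the microscopic strain to stay in a region of convexity. Our proof allows local buckling and shows that it does not propagate.
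\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with quantitative homogenization of energies of the form
\begin{equation}\label{Energy}
\int W\big(\omega(\tfrac x\varepsilon),\nabla u+\sigma g(\tfrac x\varepsilon)\big)-\sigma h(\tfrac x\varepsilon)\cdot\nabla u\,dx .
\end{equation}
Here $W(\omega,\cdot)$ has a nondegenerate minimum but need not be convex, $\omega$ is a random microstructure, and $\sigma g,\sigma h$ are a weak random eigenstrain and eigenstress. We show that at small macroscopic strain, held fixed as $\varepsilon\to0$, the central estimates of the convex theory remain true.

For linear equations, optimal estimates go back to Gloria and Otto \cite{GO}; see also \cite{AKM}. Armstrong and Smart \cite{AS} proved algebraic rates for uniformly convex energies. Fischer and Neukamm \cite{FN} obtained optimal rates for uniformly monotone systems, and \cite{AFK,CG} contain further developments. All these works need monotonicity.

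Nonlinear elasticity, named in \cite{FN} as a main motivation, has no such structure. Its homogenized energy $\Wh$ is given by a multi-cell formula \cite{Mu,MM}, and buckling can destroy strong ellipticity \cite{GMT}. For random composites, Gloria and Neukamm \cite{GN} found a quadratic expansion of $\Wh$ at the identity. Regularity of $\Wh$ near the rotations, together with rates, was established by Neukamm and Sch\"affner \cite{NS1,NS2} for periodic composites and by Neukamm, Sch\"affner and Varga \cite{NSV} for random laminates. To our knowledge these are the closest earlier results. They reduce the problem to a convex one through a uniform Lipschitz bound on the corrector. As explained in \cite{NSV}, no such bound can be expected in a general random medium: however small the load, a large sample contains regions of large strain. Those regions are the subject of this paper. For thermal instead of quenched randomness, a related difficulty was overcome by renormalization in \cite{ABKM}.

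\subsection{Summary of results}
Fix any $M\ge1$ and let $\sigma>0$ be small. For macroscopic strains $|F|<M\sigma$ we prove:
\begin{itemize}
\item $\Wh$ is $C^2$ and uniformly convex. In the case of elasticity it is $C^2$ and strongly elliptic.
\item The stress of a periodic representative volume element (RVE) of size $L$ has error $O(L^{-d/2})$. The corrector is $O(1)$ for $d\ge3$ and $O(\sqrt{\log L})$ for $d=2$. These orders are sharp already for $W(F)=|F|^2$.
\item Under a smooth small load, global minimizers converge at the rate $\varepsilon^\gamma$, for any prescribed $\gamma<d/(d+2)$.
\end{itemize}
The results have three limitations. The Gaussian fields may be an arbitrarily small fraction of the load, but the proof needs them, and they enter \eqref{Energy} additively, hence not in a pointwise frame-indifferent way. The energy has quadratic growth. Finally, we do not expect the exponent $\gamma$ to be optimal.

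\subsection{Examples}
Corollary~\ref{CorElasticity} covers the composites $\alpha(\omega(x))\dist^2(F,\SO(d))$ with $\alpha$ Lipschitz and bounded between positive constants, of any contrast. The field $\omega$ may be a mollified Bernoulli checkerboard. For the building blocks of the Gaussian field in (P2) one may take $\sum_jy_je_j$, where $(e_j)$ is an orthonormal basis of $H^q_0((-1,1)^d)$ and the $y_j$ are independent standard normal variables.

\subsection{Notation}
Let $d\ge2$, $m\ge1$, $\M=\R^{m\times d}$ and $\T_L=(\R/L\Z)^d$. We write $Q_s(x)$ for the cube of side $s$ centered at $x$, and $\theta Q$ for a concentric dilate of $Q$. Lebesgue norms over cubes and tori are normalized by volume, and $H^{-1}(Q)$ carries the corresponding dual norm. The symbol $\avg$ denotes an arithmetic mean. Probability spaces are complete, so events that quantify over minimizers are measurable.

\section{Main results}

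\subsection{Assumptions and setting}
Let $\mathsf H$ be a separable Hilbert space and let $W:\mathsf H\times\M\to\R$ be continuous. We assume, for some $0<\lambda\le\Lambda$:
\begin{itemize}
\item[(A1)] $W(\omega,0)=0$ and $W(\omega,F)\ge\lambda|F|^2$.
\item[(A2)] $F\mapsto W(\omega,F)-\Lambda|F|^2$ is concave.
\item[(A3)] On $\mathsf H\times\{|F|\le\lambda\}$ the Hessian $D^2W$ with respect to $F$ exists and is $\Lambda$-Lipschitz in both variables.
\end{itemize}
The random fields satisfy:
\begin{itemize}
\item[(P1)] $\omega(x)=\sum_{k\in\Z^d}\omega^k(x-k)$, with i.i.d.\ $\Lambda$-Lipschitz fields $\omega^k$ supported in $[-1,1]^d$.
\item[(P2)] $\zeta=(g,h)=\sum_{k\in\Z^d}\zeta^k(\cdot-k)$, with i.i.d.\ centered Gaussian fields $\zeta^k\in C^1(\R^d;\M^2)$ supported in $[-1,1]^d$ and independent of $\omega$. Their Cameron--Martin space contains $H^q_0((-1,1)^d;\M^2)$ for some integer $q$, which we may take $\ge4d+2$.
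\end{itemize}
On $\T_L$ we use the same definitions with $k\in(\Z/L\Z)^d$.

By (A1) and (A3), for $|F|\le c$ and all $G$,
\begin{equation}\label{Support}
W(\omega,F+G)\ge W(\omega,F)+DW(\omega,F)\cdot G+c|G|^2 .
\end{equation}
Hence the quasiconvex envelope of $W$ equals $W$ near $0$. It inherits (A1) and (A2). Being also separately convex, it has a Lipschitz derivative (cf.\ \cite{BKK}). Passing to the envelope does not change infima \cite{Da}. We therefore assume from now on that $W$ is quasiconvex and $DW$ is Lipschitz in $F$; otherwise ``minimizer'' refers to the relaxed functional.

The RVE energy is
\[
W_L(F):=\min_{\phi\in H^1(\T_L;\R^m)}\fint_{\T_L}W(\omega,F+\nabla\phi+\sigma g)-\sigma h\cdot(F+\nabla\phi)\,dx .
\]
The minimum is semiconcave in the Gaussian fields, hence almost surely differentiable along any fixed finite-dimensional Cameron--Martin subspace. Varying $h$ shows that the mean-free minimizer $\phi_{F,L}$, the \emph{corrector}, is almost surely unique. Varying $g$ by constants shows that the \emph{RVE stress} $DW_L(F)$ exists almost surely.

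The homogenized energy $\Wh(F)$ is the limit, as $L\to\infty$, of the expected minimum over $H^1_0((0,L)^d)$. This limit exists by subadditivity. Finally, $\ah\ge2\lambda$ denotes the homogenized tensor of $\ba(x):=D^2W(\omega(x),0)$.

Below, (A1)--(A3) and (P1)--(P2) are in force. The symbol $\mathcal C$ denotes a random constant with $\E[\exp(\mathcal C^{c}/C)]\le2$, where $c,C>0$ do not depend on $L,\varepsilon,F,f$ or $\sigma$.

\subsection{Ellipticity and optimal-order estimates}

\begin{theorem}[Ellipticity of the homogenized energy]\label{ThmEnergy}
For all $M\ge1$ and $\vartheta>0$ there is $\sigma_0>0$ such that, for $0<\sigma\le\sigma_0$, the function $\Wh$ is $C^2$ on $\{|F|<M\sigma\}$ and satisfies $|D^2\Wh-\ah|\le\vartheta$ there.
\end{theorem}

\begin{theorem}[Optimal estimates for RVEs and correctors]\label{ThmRVE}
For every $M\ge1$ there is $\sigma_0>0$ such that for $0<\sigma\le\sigma_0$, $|F|<M\sigma$ and all integers $L\ge2$,
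\[
|DW_L(F)-D\Wh(F)|\le\mathcal C\sigma L^{-d/2},\qquad
\|\phi_{F,L}\|_{L^2(\T_L)}\le\mathcal C\sigma\begin{cases}(\log L)^{1/2}&d=2,\\1&d\ge3.\end{cases}
\]
\end{theorem}

\subsection{The homogenization error}

\begin{theorem}[Convergence rate of minimizers]\label{ThmRate}
For $0<\gamma<d/(d+2)$ there is $C_\gamma$ such that the following holds for all $M\ge1$ and $0<\sigma\le\sigma_0(M,\gamma)$. Let $|F|+\|f\|_{C^q(\T_1;\M)}\le M\sigma$. Then
\[
\nabla\cdot D\Wh(F+\nabla\uh)=\nabla\cdot f\quad\text{in }\T_1
\]
has a unique mean-free solution with $|F+\nabla\uh|\le C_\gamma M\sigma$. For $\varepsilon=1/L$, every mean-free minimizer $u_\varepsilon\in H^1(\T_1;\R^m)$ of
\[
\int_{\T_1}W\big(\omega(\tfrac x\varepsilon),F+\nabla u+\sigma g(\tfrac x\varepsilon)\big)-\big(\sigma h(\tfrac x\varepsilon)+f\big)\cdot\nabla u\,dx
\]
satisfies $\|u_\varepsilon-\uh\|_{L^2}\le\mathcal C\sigma\varepsilon^\gamma$.
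\end{theorem}

\begin{corollary}[Nonlinear elasticity]\label{CorElasticity}
Let $m=d$, and replace the lower bound in (A1) by $W(\omega,F)\ge\lambda\dist^2(\mathrm{Id}+F,\SO(d))$. Then Theorems~\ref{ThmRVE} and \ref{ThmRate} remain valid. For small $\sigma$, the energy $\Wh$ is $C^2$ on $\{|F|<M\sigma\}$, with $D^2\Wh(F)G\cdot G\ge c|G|^2$ for all $G$ of rank one.
\end{corollary}

\section{Strategy and intermediate results}

\subsection{Key objects: states, weak norms and the commutator}
We divide displacements by $\sigma$ and write $W(x,z)$ for $\sigma^{-2}W(\omega(x),\sigma z)$. The noise $\zeta$ then has unit strength, the macroscopic strain satisfies $|F|\le M$, the bound \eqref{Support} holds at all $|z|\le c/\sigma$, and
\begin{equation}\label{NearLinear}
|DW(x,z+\xi)-DW(x,z)-\ba(x)\xi|\le C\min\{1,\sigma(|z|+|\xi|)\}|\xi| .
\end{equation}
We fix $F$. All estimates will be uniform in it.

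For a cube $Q$ of side $r$ put
\begin{align*}
[f]_Q&:=\sup\Big\{\fint_Qf\cdot\varphi:\varphi\in H^q_0(Q),\ r^q\|\nabla^q\varphi\|_{L^2(Q)}\le1\Big\},\\
\|v\|_Q&:=\sum_{k=1}^qr^k\sup_Q|\nabla^kv| .
\end{align*}
Then $[f]_Q\le C\|f\|_{L^1(Q)}$. For $Q'\subset Q$ of side $r'$ we have
\begin{equation}\label{Restrict}
[f]_{Q'}\le(r/r')^{q+d/2}[f]_Q,\qquad\|v\|_{Q'}\le(r'/r)\|v\|_Q .
\end{equation}

\begin{definition}
A \emph{state} on $Q$ with \emph{shift} $v=(v_1,v_2)\in C^q(\bar Q;\M^2)$ is a strain--stress pair
\[
Z=(z,\tau),\qquad z=\nabla u+g+v_1,\qquad\tau=DW(x,z),
\]
where $u\in H^1(Q)$ minimizes $\int_QW(x,\nabla u+g+v_1)-(h+v_2)\cdot\nabla u$ for its own boundary values.
\end{definition}

We call a pair \emph{compatible} if its first component is curl-free and its second is divergence-free. Thus $Z-\zeta-v$ is compatible. Adding a constant to $v$ does not change the set of states, so in local arguments we let $v$ vanish at the center of the cube.

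For a constant tensor $\bb$ put $Y^\bb Z:=\tau-\bb z$, and let $Y:=Y^{\ah}$. This is the homogenization commutator of \cite{DGO}. The state of the corrector on $\T_L$ is denoted by $Z_L$. Note that $\fint(Z_L-\zeta)=(F,DW_L(F))$. We set $\bar Z_L:=\E\fint Z_L$.

Let $K$ be a large power of $2$. A \emph{scale} is a power of $K$. A \emph{block} of scale $r$ is a cube of side $r$ centered in $\frac r{64}\Z^d$. The \emph{children} of a block $Q$ are the blocks of scale $r/K$ centered in $\frac34\bar Q$, and \emph{descendants} are iterated children. Every smaller block centered in $\frac34Q$ is a descendant. Blocks are \emph{separated} if their doubles are disjoint; their environments are then independent.

At each scale we fix a smooth partition of unity $(\pi_Q)$ by translates of one function, with $\pi_Q$ supported in $\frac13Q$, and we write $\langle f\rangle_Q=\int\pi_Qf/\int\pi_Q$. On $\T_L$ let $R$ be the largest scale $\le L/2$. The \emph{top cubes} are boundedly many cubes of side $R$ whose integer centers are $R/64$-dense; if $L$ is a scale, they are the blocks of scale $R$. We put $[f]_\T:=\max[f]_Q$ over the top cubes. This norm is equivalent to the rescaled $H^{-q}(\T_L)$ norm.

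The parameters of the proof are chosen in the order
\[
K;\quad\eta;\quad\eta_0,\ \Gamma,\ I;\quad\epsilon;\quad C_*;\quad\lambda_0;\quad r_0\ll r_1\ll r_2;\quad\sigma_0 .
\]
Here $\eta,\eta_0,\epsilon,\sigma_0$ are small, the others are large, and $r_0,r_1,r_2$ are scales. The parameters up to $\epsilon$ do not depend on $M$. Constants $C,c$ may depend on $K$. They never depend on a small parameter that they multiply, nor on $r_0,r_1,r_2,\sigma$, except that in Section~\ref{SecTheorems} they may depend on $r_0,r_1,r_2$. We abbreviate
\begin{gather*}
\mu_r:=(r/r_0)^{-d/2},\qquad\kappa_r:=e^{(\log r)^{1/4}},\qquad\delta_r:=e^{-(\log r)^{1/3}},\\
\Omega_r:=\kappa_r\mu_r,\qquad A:=r_0^{d/2}.
\end{gather*}
Thus $\mu_r$ is the size of fluctuations, $\kappa_r$ is a tolerance and $\delta_r$ is an accuracy. Note that $\delta_r^c\kappa_r^C$ is summable over scales, and that $\exp(-c\kappa_r^c)$ decays faster than any power of $r$.

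\subsection{The strategy of proof: an induction over scales}
The theorems follow from the next proposition.

\begin{proposition}\label{PropMain}
There are tensors $\bb_\ell$ such that the following holds at every scale $\ell\ge r_0$.
\begin{itemize}
\item[(H1)] $\E[Z_{K\ell}-\zeta-\bar Z_{K\ell}]_\T^2\le C_*^2\mu_\ell^2$. If $\ell>r_0$, then $|\bar Z_{K\ell}-\bar Z_\ell|\le\delta_\ell^{1/4}\mu_\ell$.
\item[(H2)] With probability at least $1-\delta_\ell$, a given block $Q$ of scale $\ell$ is \emph{accurate}. This means that $[Y^{\bb_\ell}(Z-Z')]_{Q/2}\le\delta_\ell\mu_\ell$ for any two states on $Q$ which both obey $[Z-\zeta-\bar Z_{K\ell}]_Q+\Gamma\|v\|_Q\le\kappa_\ell^2\mu_\ell$.
\item[(H3)] $\bb_\ell=\ah$ for $\ell\le r_2$, and $|\bb_\ell-\bb_{\ell/K}|\le\delta_\ell$ for $\ell>r_2$.
\end{itemize}
\end{proposition}

We first explain the difficulty. A highly strained region can snap between two configurations. The resulting field decays like $|x|^{-d}$, which is not integrable, so rarity of such regions does not by itself rule out macroscopic avalanches. The proof has three ingredients.
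\begin{itemize}
\item The difference of two minimizers can be cut along a suitable rough surface at a cost controlled by weak norms. A nonlinear response thus produces a localized excitation of low energy.
\item By (H2) and a volume estimate in the Gaussian variables, $n$ such excitations have exponentially small probability. This gives an approximately linear response at amplitudes far below $\mu_r$.
\item Gaussian integration by parts makes this response self-averaging, which restores (H2) at a larger scale.
\end{itemize}
The multiscale bookkeeping is in the spirit of \cite{FS,BK}, and the use of harmonic approximation follows \cite{AL,AS}.

In the remaining statements of this section, \emph{(H1)--(H3) are assumed at all scales in $[r_0,\ell)$}, where $\ell>r_0$. We put $\bar Z:=\bar Z_\ell$, so that $|\bar Z-\bar Z_{Kr}|\le\mu_r$ for $r<\ell$. The \emph{size} of a state is
\[
|Z|_Q:=[Z^\circ]_Q+\Gamma\|v\|_Q,\qquad Z^\circ:=Z-\zeta-\bar Z .
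\]
A state on a block of scale $r$ is \emph{admissible} if $|Z|_Q\le\Omega_r$. Let $E(Q,a)$ be the event that every state on $Q$ with $|Z|_Q\le a$ satisfies $[YZ^\circ]_{7Q/8}\le\eta a$. It depends only on the environment in $Q$.

\begin{lemma}[Large fields]\label{LemLarge}
Let $Q$ have integer center and scale $r\ge r_0$, and let $\lambda_0\mu_{\ell/K}\le a\le A$. Then
\[
\P[E(Q,a)\text{ fails}]\le C\exp(-c(a/\mu_r)^c).
\]
This also holds for $\ell=\infty$, with $\bar Z=\lim_r\bar Z_r$ and $0<a\le A$.
\end{lemma}

Now let $\ell>r_2$ and $Z:=Z_{K\ell}$. For a state $Z'$ with shift $v$ put
\[
\Delta_Q(Z'):=[Z'-Z]_Q+\Gamma\|v\|_Q .
\]
An event is \emph{overwhelming} if it fails with probability at most $C_k\ell^{-k}$ for every $k$.

\begin{proposition}[Linear response]\label{PropResponse}
The following event is overwhelming: for every block $Q$ of scale $r\in[\ell^{0.99},\ell)$ and every admissible state $Z'$ on $Q$,
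\[
[Y(Z'-Z)]_{Q/3}\le2\eta\Delta_Q(Z')+\ell^{-2d/3}.
\]
\end{proposition}

Let $H$ be a power of $K^2$ with $\sqrt{\log\ell}\le\log H\le2\sqrt{\log\ell}$. Put $t(r):=\ell^{-d/2}r/\ell$ and $T(r):=3\kappa_\ell^2\mu_\ell(\ell/r)^{d/3}$. For a block $Q$ of scale $r$ define
\[
\cA_\theta(Q,\bb):=\sup\Big\{\frac{[Y^\bb(Z'-Z)]_{\theta Q}}{\Delta_Q(Z')+t(r)}:Z'\text{ a state on }Q,\ \Delta_Q(Z')\le T(r)\Big\}\le C .
\]
Its $L^2(\P)$ norm does not depend on the position of $Q$ and is denoted by $\mathsf a_\theta(r,\bb)$.

\begin{lemma}[Self-averaging]\label{LemAverage}
Let $\ell^{0.99}\le r\le\ell/H^3$. Suppose that $|\bb-\ah|\le\sqrt\eta$ and $\mathsf a:=\mathsf a_{1/3}(r,\bb)\le\sqrt\eta$. Then there is a deterministic tensor $\be$ with
\[
|\be|\le C\mathsf a+H^{-c},\qquad\mathsf a_{1/2}(H^3r,\bb+\be)\le C\sqrt\eta\,\mathsf a+H^{-c}.
\]
\end{lemma}

\section{Proof of the main results}

\subsection{Ingredients from regularity theory}
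The next three lemmas are proved in the appendix. In all of them $Q$ is a cube of side $r$.

\begin{lemma}\label{LemCacc}
(a) Let $w$ minimize $\int_Q\Phi(x,\nabla w)$ for its boundary values, where $c|\xi|^2-G^2\le\Phi(x,\xi)\le C|\xi|^2+G^2$. There is $p_0\in(2,4]$ such that, for $2\le p\le p_0$ and $\theta<1$,
\[
\|\nabla w\|_{L^p(\theta Q)}\le C_\theta([\nabla w]_Q+\|G\|_{L^p(Q)}).
\]
(b) Let $Z$ be a state without shift, and let $r\ge r_0$. If $r+[Z]_Q+\|\zeta\|_{C^1(Q)}\le B$ and $\sigma\le\sigma(B)$, then $|z|\le C(B)$ on $\frac78Q$.
\end{lemma}

Part (a), the energy estimate and stationarity give $\E\|Z_L\|_{L^{p_0}(Q)}^{p_0}\le C$ for every block $Q$.

We call $Q$ \emph{typical} if $\|\zeta\|_{L^4(Q)}\le C$ and, for all $|\xi|\le1$, the solution $\phi_\xi\in H^1_0(Q)$ of $\nabla\cdot\ba(\xi+\nabla\phi_\xi)=0$ satisfies
\begin{equation}\label{Linear}
\|\phi_\xi\|_{L^2(Q)}+\|\ba(\xi+\nabla\phi_\xi)-\ah\xi\|_{H^{-1}(Q)}\le r^{1-\alpha}.
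\end{equation}
For some $\alpha>0$, a cube is typical with probability at least $1-Ce^{-r^\alpha}$. This follows from Gaussian concentration and the algebraic rate for the linear Dirichlet problem in \cite[Chapter~2]{AKM}, which, as noted there, holds for systems. It is our only input from quantitative homogenization.

\begin{lemma}\label{LemLinear}
If $Q$ is typical, $\frac12\le\theta<1$, and $Z-v$ is compatible, then
\[
[YZ]_{\theta Q}\le C\|\tau-\ba z\|_{L^2(\theta Q)}+Cr^{-\alpha}(\|Z\|_{L^2(\theta Q)}+\|v\|_Q).
\]
\end{lemma}

For an elliptic tensor $\bb$ put $\cK^\bb f:=(\nabla\varphi,\bb\nabla\varphi+f)$, where $-\nabla\cdot\bb\nabla\varphi=\nabla\cdot f$. Given $n\ge C$ and a $1$-Lipschitz function $\rho:\R^d\to[1,K^{-n}r]$, let $Q^x$ be a block of scale in $(\rho(x)/K,\rho(x)]$ with center nearest to $x$. Set
\[
f^*(x):=\sup\{[f]_{Q_s(x)}:\rho(x)\le s\le3K^{-n}r\}.
\]
Note that $[f]_{Q^x}\le Cf^*(x)$.

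\begin{lemma}\label{LemCZ}
Let $Z-v$ be compatible on $Q$, with $[Z]_Q+\|v\|_Q\le a$. Let $\frac14\le\theta<\theta'<1$ and $\frac54\le p\le4$, and put $y(x):=[Y^\bb Z]_{Q^x/3}$.
\begin{itemize}
\item[(a)] For a cutoff $\chi$ between $\theta Q$ and $\theta'Q$ we have, on $\theta Q$,
\[
Z=\cK^\bb(\chi Y^\bb Z)+(\xi,\bb\xi),\qquad|\xi|+r|\nabla\xi|\le C(\theta'-\theta)^{-C}a .
\]
In particular, for $Q'\subset\theta Q$ of side $r/K$ there is a constant $\xi'$ with
\begin{equation}\label{Excess}
|\xi'|\le Ca,\qquad[Z-(\xi',\bb\xi')]_{Q'}\le Ca/K+CK^{q+d}[Y^\bb Z]_{\theta'Q}.
\end{equation}
These constants do not depend on $K$.
\item[(b)] $[Y^\bb Z]_{\theta Q}\le C\|y\|_{L^1(\theta'Q)}$ and $\|(\cK^\bb(\chi Y^\bb Z))^*\|_{L^p(Q)}\le C\|y\|_{L^p(\theta'Q)}$, uniformly for $\theta'-\theta\ge K^{-n/2}$. The same holds on a torus without cutoff.
\item[(c)] If $Z^*\le K^{(q+d)n}a$ and $y\le\sqrt\eta\,Z^*+G$ on $\theta'Q$, then
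\[
\|Z^*\|_{L^p(\theta Q)}\le C(a+\|G\|_{L^p(\theta'Q)}).
\]
The first hypothesis is automatic when $\rho\equiv K^{-n}r$.
\end{itemize}
\end{lemma}

\subsection{Consequences of the large-field estimate}
By \eqref{Excess} and the smallness of $\eta$, there is $C_1$ independent of $K$ such that, whenever $Z-v$ is compatible,
\begin{equation}\label{Descent}
[Z]_Q+\Gamma\|v\|_Q\le a,\quad[YZ]_{\theta'Q}\le\eta a\quad\Longrightarrow\quad[Z]_{Q'}+\Gamma\|v\|_{Q'}\le C_1a .
\end{equation}
Here $Q'$ has side $r/K$ and center in $\theta\bar Q$, and $(\theta,\theta')$ is $(\frac34,\frac78)$ or $(\frac3{10},\frac13)$. Let $C_0=C_0(d)\ge1$ be such that the boundary of a dilate of a block meets at most $C_0K^{d-1}$ children. We require $K\ge4C_0C_1^2$.

A block of scale $r\in[r_0,\ell]$ is \emph{stable} if $E(Q,a)$ holds for all dyadic $a\in[\kappa_r^{1/2}\mu_r,A]$. By Lemma~\ref{LemLarge} this fails with probability at most $C\exp(-c\kappa_r^c)$. For a stable block $Q$, a child $Q'$ and a state with $|Z|_Q\le A/2$, \eqref{Descent} gives
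\begin{equation}\label{Stable}
|Z|_{Q'}/\mu_{r/K}\le K^{-1/2}\max\{|Z|_Q/\mu_r,\kappa_r^{1/2}\}.
\end{equation}
In particular, admissibility passes to the children.

Next consider a minimizer on $\T_L$ with mean gradient $F+\xi$ and periodic shift $v=(0,v_2)$. Assume that $|\xi|$, $\|v\|:=\max_Q\|v\|_Q$ (over the top cubes) and $\|\zeta\|_{L^2}$ are bounded by a constant. The energy estimate then bounds its size on the top cubes by $A/2$. We have $Z^\circ=(\xi,\ah\xi)+v+\cK^{\ah}Y(Z^\circ-v)$, so $[Z^\circ]_\T\le C(|\xi|+\|v\|+[YZ^\circ]_\T)$. If $E(Q,a)$ holds for the top cubes and all dyadic $a\in[a_0,A]$, the last term can be absorbed. Thus, on the top cubes,
\begin{equation}\label{Top}
|Z|_Q\le C(a_0+|\xi|+\Gamma\|v\|).
\end{equation}

Finally let $L\le K\ell$ and let $Q$ have scale $r\in[r_0,L/2]$. Use \eqref{Top} and descend to $Q$ by \eqref{Descent}, with amplitude $t\mu_rC_1^{-i}$ at scale $K^ir$. This amplitude is at least $2^it\mu_{K^ir}$, so Lemma~\ref{LemLarge} and a union bound give
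\begin{equation}\label{Tail}
\P[\,|Z_L|_Q>t\mu_r]\le C\exp(-ct^c)\qquad\text{whenever }t\mu_r\le A .
\end{equation}

\subsection{The induction step}

\begin{proof}[Proof of Proposition~\ref{PropMain}]
\textbf{Step 1: (H1).} For $\ell=r_0$ this is the energy estimate. Let $\ell>r_0$ and $\bb:=\bb_{\ell/K}$. By (H3), $|\bb-\bb_r|\le\delta_r^{1/2}$ for $r<\ell$.

Let $Z,Z'$ be corrector states on tori of size $\ell$ or $K\ell$, whose environments agree on a block $Q$ of scale $r\in[r_0,\ell)$. Then
\begin{equation}\label{Local}
\E[Y^\bb(Z-Z')]_{Q/2}^2\le\delta_r^{2/3}\mu_r^2 .
\end{equation}
Indeed, if both states are admissible, the norm is at most $C\delta_r^{1/2}\Omega_r$ when $Q$ is accurate, and at most $C\Omega_r$ otherwise. The remaining event has probability at most $C\exp(-c\kappa_r^c)$ by \eqref{Tail}, and we use the $p_0$-th moments on it.

Put $X:=Y^\bb Z_{K\ell}^\circ$ and $X^r:=\sum_Q\pi_Q\E[X|\mathcal F_Q]$. Here $Q$ runs over the blocks of scale $r$, and $\mathcal F_Q$ is generated by the pairs $(\omega^k,\zeta^k)$ that affect $Q$. Resampling the other pairs and using \eqref{Local} gives $\E[X-X^r]_{Q'}^2\le C\delta_r^{2/3}\mu_r^2$ on blocks $Q'$ of scale $r$ or $Kr$.

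The field $X^{Kr}-X^r$ has range of dependence $Cr$. Moreover $[\pi_Qf]_\T\le C(r/\ell)^d[f]_Q$ for blocks $Q$ of scale $Kr$. By orthogonality in $H^{-q}(\T_{K\ell})$, the centered part of $X^{Kr}-X^r$ therefore has mean square norm at most $C(r/\ell)^d\delta_r^{2/3}\mu_r^2=C\delta_r^{2/3}\mu_\ell^2$. In the same way $X^{r_0}$ contributes $C\mu_\ell^2$. Telescoping gives
\[
(\E[X-\E X]_\T^2)^{1/2}\le C\Big(1+\sum_{r\ge r_0}\delta_r^{1/3}\Big)\mu_\ell\le C\mu_\ell .
\]
The function $\E X$ is $\Z^d$-periodic and bounded in $L^2$, so it differs from its mean by $C\ell^{-q}$ in $[\cdot]_\T$. Applying $\cK^\bb$ proves the first claim, with $C_*$ independent of $\lambda_0$ and $r_0$.

For the second claim use \eqref{Local} with $Z_{K\ell}$, $Z_\ell$ and $r=\ell/K$. It suffices to note that $\E\langle Z_L\rangle_Q=\bar Z_L$ and that both means have first component $F$.

\textbf{Step 2: (H2) for $\ell\le r_2$.} Let $Q$ be typical and let $Z,Z'$ be as in (H2). By Lemma~\ref{LemCacc}(a) and \eqref{NearLinear}, both states satisfy $\|\tau-\ba z\|_{L^2(7Q/8)}\le C(r_0)\sigma^c$. Lemma~\ref{LemCacc}(a), applied to the linear system for their difference, gives $\|Z-Z'\|_{L^2(Q/2)}\le C\kappa_\ell^2\mu_\ell+C(r_0)\sigma^c$. Lemma~\ref{LemLinear} now yields (H2) with $\bb_\ell=\ah$, provided $\sigma$ is small in terms of $r_2$.

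\textbf{Step 3: (H2) for $\ell>r_2$.} Let $i_*:=\lfloor\sqrt{\log\ell}/1000\rfloor$ and $r:=\ell H^{-3i_*}\ge\ell^{0.99}$. Since $T(r)\le\Omega_r/2$, Proposition~\ref{PropResponse} and \eqref{Tail} give $\mathsf a_{1/3}(r,\ah)\le3\eta$.

Apply Lemma~\ref{LemAverage} $i_*$ times, using $\mathsf a_{1/3}\le C\mathsf a_{1/2}$. Each application halves $\mathsf a$, up to an error $CH^{-c}$. The tensor moves in total by at most $C\eta+Ci_*H^{-c}\le\sqrt\eta$, so the hypotheses persist. We obtain $\bb_\ell$ with $\mathsf a_{1/2}(\ell,\bb_\ell)\le\exp(-c\sqrt{\log\ell})$. By \eqref{Tail}, on an overwhelming event all states in (H2) have $\Delta_Q\le T(\ell)$. Chebyshev's inequality proves (H2).

\textbf{Step 4: (H3).} Let $|\xi|=\Omega_\ell$ and let $Z'$ be the corrector state on $\T_{K\ell}$ for $F+\xi$. With positive probability, $\|\zeta\|_{L^2}\le C$ and the boundedly many blocks of scales $\ell$ and $\ell/K$ are all stable and accurate. By \eqref{Top}, (H2) then applies to $Z_{K\ell}$ and $Z'$ at both scales. Averaging over the torus gives $|(\bb_\ell-\bb_{\ell/K})\xi|\le C\delta_\ell\mu_\ell$, which implies (H3).
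\end{proof}

\subsection{Proof of the theorems}\label{SecTheorems}
We now take $\ell=\infty$ and write $\bar Z=\bar Z(F)=(F,\bar\tau(F))$ and $\bb(F)=\lim_r\bb_r$.

\begin{proof}[Proof of Theorems~\ref{ThmEnergy} and \ref{ThmRVE}]
For bounded $L$ the energy estimate suffices, so let $L$ be large. We first remove the restriction in \eqref{Tail}. For $t\ge C$ we have
\[
\P[\|Z_L^\circ\|_{L^2(Q)}>t]\le C\exp(-c(rt)^c).
\]
To see this, apply \eqref{Tail} with amplitude $A$ and Lemma~\ref{LemCacc}(a) on a concentric cube of side about $crt^{2/d}$. If there is no such cube in the torus, use the energy estimate and Gaussian concentration instead.

Hence $[Z_L^\circ]_Q\le\mathcal Cr^{-d/2}$ at every scale $r\in[r_0,L/2]$. On the top cubes this gives $|DW_L(F)-\bar\tau(F)|\le\mathcal CL^{-d/2}$. The corrector bound follows by Minkowski's inequality from the Littlewood--Paley estimate
\[
\|\phi\|_{L^2(\T_L)}^2\le C\|\nabla\phi\|_{L^2(\T_L)}^2+C\sum_{r_0\le r\le L/2}r^2\avg_{x\in\Z^d}[\nabla\phi]_{Q_r(x)}^2 .
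\]
Cutting off the corrector in a layer of width $\theta L$ changes the expected energy by at most $C\theta+o(1)$. Conversely, Dirichlet competitors are periodic. Thus $\E W_L\to\Wh$. The derivatives $\E DW_L$ converge uniformly, so $D\Wh=\bar\tau$. This proves Theorem~\ref{ThmRVE}.

For small $\xi$ choose a scale $r$ with $\mu_{Kr}<|\xi|\le\mu_r$. Let $Z,Z'$ be the states on $\T_{Kr}$ for $F$ and $F+\xi$. By \eqref{Top}, the proof of \eqref{Local} applies to them and gives $|\E\fint Y^{\bb(F)}(Z'-Z)|\le C\delta_r^{1/3}\mu_r$. Together with (H1) at both strains, this yields
\[
|\bar\tau(F+\xi)-\bar\tau(F)-\bb(F)\xi|\le C\delta_r^{1/4}|\xi| .
\]
So $\bar\tau$ is uniformly differentiable, hence $C^1$, and $D^2\Wh=\bb$. Finally $|\bb-\ah|\le\sum_{r>r_2}\delta_r\le\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRate}]
On $\T_L$ the minimizer $u$ defines a state with shift $v=(0,f(\cdot/L))$. We apply the preceding results with $2C_\gamma M$ in place of $M$ and with $\vartheta\le1/K$, where $C_\gamma:=C\Gamma$. This is legitimate because $\Gamma$ does not depend on $M$.

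Let $r\sim L^{2/(d+2)}$ be a scale and put $a_0:=L^{-\gamma}$, so that $a_0\ge L^c\mu_r$. By Lemma~\ref{LemLarge}, outside an event of probability $C\exp(-L^c)$ the events $E(Q,a)$ hold simultaneously for all integer cubes of scales in $[r,L/2]$, all dyadic $a\in[a_0,A]$, and all centers $\bar Z(F')$ with $F'$ in an $a_0/K$-net. We may also assume $\|\zeta\|_{L^2}\le C$.

By \eqref{Top}, the size on the top cubes relative to $\bar Z(F)$ is at most $C\Gamma M$. Suppose the size on a cube is at most $a\ge a_0$ relative to $\bar Z(F')$. By \eqref{Excess} and Theorem~\ref{ThmEnergy}, the size on a cube of the next scale is at most $Ca/K$ relative to some $\bar Z(F'')$ from the net, with $|F''-F'|\le Ca$. Here $C$ does not depend on $K$. We choose $K$ with $C/K\le K^{-\gamma(d+2)/d}$.

Iterating down to scale $r$, the size becomes at most $Ca_0$, and the centers stay within $C_\gamma M/2$. Let $\varrho$ be a mollifier of radius $r/100$ and $U:=u*\varrho$. Then, pointwise,
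\[
|F+\nabla U|\le C_\gamma M,\qquad|(\tau-h)*\varrho-\bar\tau(F+\nabla U)|\le Ca_0 .
\]
Since $\tau-h-f(\cdot/L)$ is divergence-free, $U$ solves the homogenized equation up to the divergence of a field bounded by $Ca_0$. Moreover $\|u-U\|_{L^2}\le Cr\le CLa_0$.

The map $\bar\tau$ is strongly monotone on the ball. After rescaling to $\T_1$, the functions $U$ therefore form a Cauchy sequence in $H^1$ as $L\to\infty$. They converge at the rate $a_0$ to the unique solution $\uh$. On the exceptional event we use the energy estimate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorElasticity}]
As in \cite{FT,CDKM,NS1}, we add a null Lagrangian. Let $N(F):=\frac12((\operatorname{tr}F)^2-\operatorname{tr}F^2)$. If $R\in\SO(d)$ has rotation angles $\theta_j$, then
\[
N(R-\mathrm{Id})=\sum_j|e^{i\theta_j}-1|^2+4\sum_{j<k}(1-\cos\theta_j)(1-\cos\theta_k)\ge\tfrac12|R-\mathrm{Id}|^2 .
\]
Hence $W+c_0N$ satisfies (A1)--(A3) for small $c_0>0$. Since $N$ is quadratic, the functional for $W$ with noise $(g,h)$ differs from the functional for $W+c_0N$ with noise $(g,h+c_0DN(g))$ only by $c_0N(F)$ and a term independent of $u$ and $F$. The new noise satisfies (P2), and $N$ vanishes on matrices of rank one.
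\end{proof}

\section{Estimates on large fields}

\begin{proof}[Proof of Lemma~\ref{LemLarge}]
Let $p=\frac54$, let $n$ be a large constant, and put $J:=K^{(q+d)n}$ and $\Theta:=(a/\lambda_0\mu_r)^{2/d}$. Fix $0<\beta<\min\{\alpha,1\}$. We show that
\begin{equation}\label{LargeClaim}
\P[E(Q,a)\text{ fails}]\le\exp(-\Theta^\beta)\qquad\text{if }\Theta\ge K^{n+1},
\end{equation}
by downward induction on $a$.

\textbf{Step 1: $a\ge\lambda_0$.} Let $Q$ be typical and $|Z|_Q\le a$. Lemma~\ref{LemCacc}(a) and \eqref{NearLinear} give $\|\tau-\ba z\|_{L^2(7Q/8)}\le1$ for small $\sigma$. Lemma~\ref{LemLinear}, applied to $Z^\circ$, then gives $[YZ^\circ]_{7Q/8}\le C+Cr^{-\alpha}a\le\eta a$. Since $\Theta\le r$, \eqref{LargeClaim} follows.

\textbf{Step 2: a sufficient condition for $a<\lambda_0$.} Let $s$ be the smallest scale with $\lambda_0\mu_s\le a$. Then $r_0<s<\ell$ and $r/s\le\Theta\le Kr/s$, so $s\le K^{-n}r$. Put $a':=CJa$.

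Call a block $Q'$ of scale $s$ \emph{defective} if some state with $|Z|_{Q'}\le a'$ has $[YZ^\circ]_{Q'/3}>\eta^2a$. By (H1) and (H2), with probability at least $1-\delta_s-C/\lambda_0$ the block is accurate and $|Z_{Ks}|_{Q'}\le\sqrt{\lambda_0}\mu_s$. As $a'\le\kappa_s^2\mu_s/2$, comparison with $Z_{Ks}$ then gives
\[
[YZ^\circ]_{Q'/3}\le C\sqrt{\lambda_0}\mu_s+C|\bb_s-\ah|a'\le\eta^2a .
\]
So the probability of a defect is as small as we wish.

We claim that $E(Q,a)$ holds under the following two conditions.
\begin{itemize}
\item[(i)] At most a fraction $J^{-p}$ of the blocks of scale $s$ in $Q$ is defective.
\item[(ii)] For each scale $r'\in[s,K^{-n}r]$, the event $E(Q',a')$ fails for at most a fraction $\varphi(r'):=J^{-p}(s/r'+(r'/r)^{1/2})$ of the blocks of scale $r'$ in $Q$.
\end{itemize}
Let $|Z|_Q\le a$ and define
\[
\rho(x):=\max\big\{s,\ \sup\{s'-|x-x'|:Q_{s'}(x')\subset Q,\ [Z^\circ]_{Q_{s'}(x')}\ge Ja\}\big\}.
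\]
By \eqref{Restrict}, $\rho\le K^{-n}r$. On $\frac{15}{16}Q$ we have $(Z^\circ)^*\le Ja$ and $|Z|_{Q^x}\le a'$. Wherever $\rho(x)>s$, we also have $(Z^\circ)^*(x)\ge cJa$, because $Q_{3s'}(x)$ contains one of the cubes in the supremum.

Let $y(x)=[YZ^\circ]_{Q^x/3}\le CJa$. By (i) and (ii), outside a set of relative measure $CJ^{-p}$ we have $y\le\eta^2a$ where $\rho=s$, and $y\le C\eta(Z^\circ)^*$ where $\rho>s$. Lemma~\ref{LemCZ}(c) gives $\|(Z^\circ)^*\|_{L^p(9Q/10)}\le Ca$. Thus $\{\rho>s\}$ also has relative measure at most $CJ^{-p}$ in $\frac9{10}Q$. By Lemma~\ref{LemCZ}(b),
\[
[YZ^\circ]_{7Q/8}\le C\eta^2a+CJ^{1-p}a\le\eta a .
\]

\textbf{Step 3: probabilities.} Suppose a local event on blocks of scale $r'$ has probability at most $P$. If it occurs for more than a fraction $\varphi$ of the blocks in $Q$, it occurs for $k=\lceil c\varphi(r/r')^d\rceil$ separated blocks. This has probability at most $(CP/\varphi)^k$. Hence (i) fails with probability at most $\frac12e^{-\Theta}$.

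For (ii) put $X:=r/r'$. The parameter $\Theta'$ of $(Q',a')$ satisfies $\Theta'\ge J^{2/d}\Theta/X\ge J^{2/d}r'/s$. The induction hypothesis gives $CP/\varphi(r')\le\exp(-\Theta'^\beta/2)$. Since $k\ge(cJ^{-p}X^{d-1/2})^{3\beta/2d}$, we obtain
\[
k\Theta'^\beta\ge cJ^{\beta/8d}X^{\beta/8}\Theta^\beta .
\]
Summing $\exp(-k\Theta'^\beta/2)$ over $r'$ proves \eqref{LargeClaim} if $n$ is large.
\end{proof}

\section{Linear response of minimizers}

Throughout this section $Z=Z_{K\ell}$. We write $u=Fx+\phi_{F,K\ell}$ for its displacement and $\cE$ for the energy.

A block of scale $r\in[r_1,\ell)$ is \emph{good} if it is typical and accurate, if $\|\zeta\|_{C^1(Q)}\le r$, and if it and all its descendants of scale $\ge\sqrt r/K$ are stable. This is a local event, and it fails with probability at most $\epsilon$.

\begin{definition}
A pair $(Q,a)$ is \emph{soft} if $Q$ is good, $Z$ is admissible on $Q$, and there are an admissible state $Z'$, with displacement $u'$, and a function $\tilde u\in u+H^1_0(Q)$ such that
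\begin{gather*}
\Delta_Q(Z')\le a,\qquad[Y(Z'-Z)]_{Q/3}>\eta_0a,\\
\nabla\tilde u=\nabla u'\text{ on }\tfrac12Q,\qquad\cE(\tilde u)-\cE(u)\le C_2a^2|Q| .
\end{gather*}
Here $C_2$ is the constant in \eqref{CutCost} below.

A pair $(Q,a)$ of scale $r_1$ is \emph{regular} if $Q$ is good. At larger scales, $(Q,a)$ is \emph{regular} if $Q$ is good, $(Q,a)$ is not soft, and for each $a'\in\{K^{q+d}a,C_1a\}$ there are no eight separated children $Q'$ with $(Q',a')$ irregular.
\end{definition}

\subsection{Soft blocks are rare}
The next lemma plays the role that the Minami estimate \cite{Mi} has for random operators. Its use of concavity in the disorder goes back to \cite{AW}.

\begin{lemma}\label{LemSoft}
Let $Q_1,\dots,Q_n$ be separated blocks of one scale $r\in[r_1,\ell)$, and let $a>0$. Then
\[
\P[\text{all }(Q_i,a)\text{ are soft}]\le(C\epsilon)^n,\qquad\P[\text{all }(Q_i,a)\text{ are irregular}]\le e^{-In}.
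\]
\end{lemma}

\begin{proof}
\textbf{Step 1: test fields.} Write $\bb=\bb_r$ and let $\chi$ be a cutoff between $\frac13Q$ and $\frac12Q$. Let $\nu=(k,\xi,j)$, with $k\in\Z^d$, $\xi$ in the standard basis of $\M$, and $0\le j\le3$. Put
\[
\chi_\nu:=\chi\cos(2\pi k\cdot x/r+j\pi/2),\qquad\varphi_\nu:=\chi_\nu\xi,\qquad\nn:=1+|k| .
\]
On a good block, any two states of size at most $2\Omega_r$ satisfy
\begin{equation}\label{Range}
\Big|\fint_QY^\bb(Z'-Z'')\cdot\varphi_\nu\Big|\le R_\nu:=\epsilon r^{-d/2}\nn^{d+1}.
\end{equation}
Indeed, (H2) bounds the left side by $C\delta_r\mu_r\nn^q$. It is also at most $C\Omega_r\nn^d$. For $\nn\le\sqrt r$ this follows from \eqref{Stable} and a partition of unity at scale about $r/\nn$, and for $\nn>\sqrt r$ from Lemma~\ref{LemCacc}(a). Interpolation gives the bound $C\delta_r^{1/q}\Omega_r\nn^{d+1}$, which proves \eqref{Range} since $r\ge r_1$.

Fourier expansion gives $[f]_{Q/3}\le C\sup_\nu\nn^{d-q}|\fint_Qf\cdot\varphi_\nu|$. So if $(Q,a)$ is soft, there is $\nu$ with
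\begin{equation}\label{Jump}
\fint_QY^\bb(Z'-Z)\cdot\varphi_\nu\le-2s_\nu,\qquad s_\nu:=c\eta_0a\nn^{q-d}.
\end{equation}
By \eqref{Range}, necessarily $s_\nu\le R_\nu$.

Fix indices $\nu_1,\dots,\nu_n$, and write $\varphi_i,s_i,R_i$ for the corresponding objects on $Q_i$. Put $v_i:=(\varphi_i,\bb^T\varphi_i)$. By (P2) we may write $\zeta=\zeta^0+\sum_iy_iv_i$, where the $y_i$ are independent centered Gaussians, independent of $\zeta^0=(g^0,h^0)$. Their standard deviations are at least $t_i^*:=c\Gamma^{-1}r^{-d/2}\langle\nu_i\rangle^{-q}$.

Condition on $\omega$ and $\zeta^0$, and partition $\R^n$ into boxes with sides $t_i^*$. Let $S$ be the set of $y$ in one box for which all pairs are soft with the indices $\nu_i$. Put $P_i(y):=\fint_{Q_i}Y^\bb Z(y)\cdot\varphi_i$. For $y,y'\in S$, the pair $Z(y')$ is a state in the environment $y$, with shift $(y_i'-y_i)v_i$ and size at most $2\Omega_r$. Therefore $|P_i(y)-P_i(y')|\le R_i$.

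\textbf{Step 2: a monotonicity inequality.} Let $\cE_y$ be the energy for the noise $y$, minus the quantity $\sum_i\int(y_i\bb g^0+\frac12y_i^2\bb\varphi_i)\cdot\varphi_i$, which does not depend on the displacement. Put $\psi_i:=\chi_{\nu_i}\phi_{\xi_i}$, with $\phi_\xi$ from \eqref{Linear}.

Let $U$ be $u$ or the competitor $\tilde u$ in $Q_i$. Let $(z_U,\tau_U)$ be its strain and stress in the environment $y$. For $|t|\le t_i^*$, Taylor expansion gives
\begin{align*}
\frac{\cE_{y+te_i}(U+t\psi_i)-\cE_y(U)}{|Q_i|}
&\le t\fint_{Q_i}(\tau_U-\bb z_U)\cdot\varphi_i+(\tau_U-h)\cdot\nabla\psi_i\\
&\quad+\frac{t^2}2\fint_{Q_i}\ba(\varphi_i+\nabla\psi_i)\cdot(\varphi_i+\nabla\psi_i)-\bb(\varphi_i+2\nabla\psi_i)\cdot\varphi_i\\
&\quad+C\sigma^c\langle\nu_i\rangle^2t^2 .
\end{align*}
For the last term we used \eqref{NearLinear} and the bounds $\|z_U\|_{L^2(Q_i/2)}\le C$ and $\|\nabla\psi_i\|_{L^{p_0}(Q_i)}\le C\langle\nu_i\rangle$.

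By \eqref{Linear} and an integration by parts, the second integral is at most $C(r^{-\alpha}+|\bb-\ah|)\langle\nu_i\rangle^2$. So the quadratic terms together are at most $\epsilon_it^2$, where $\epsilon_i:=\epsilon\langle\nu_i\rangle^2$.

For $U=u$ the coefficient of $t$ is $P_i(y)$. For $U=\tilde u$ we have $(z_U,\tau_U)=Z'+O(a/\Gamma)$ on $\frac12Q_i$. By the Euler--Lagrange equation of $Z'$ and \eqref{Jump}, the coefficient is then at most $P_i(y)-2s_i+C\langle\nu_i\rangle a/\Gamma\le P_i(y)-s_i$, provided $\Gamma\ge C/\eta_0$.

Let $y,y'\in S$ and $t:=y'-y$. We use the better of the two competitors in each block. For $G:=r^{-d}\min\cE_\cdot$ this gives
\[
G(y')\le G(y)+\sum_i\big(t_iP_i(y)+\epsilon_it_i^2-(s_it_i-C_2a^2)_+\big).
\]
Add the same inequality with $y$ and $y'$ exchanged. With $\tilde P_i(y):=P_i(y)-2\epsilon_iy_i$ we obtain
\begin{equation}\label{Monotone}
\sum_i(s_i|t_i|-C_2a^2)\le\sum_it_i\big(\tilde P_i(y)-\tilde P_i(y')\big).
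\end{equation}

\textbf{Step 3: volume.} On $S$ the function $\tilde P_i$ oscillates by at most $3R_i$. Split $S$ into at most $\prod_i(CR_i/s_i)$ classes, on each of which every $\tilde P_i$ oscillates by at most $s_i/2$. By \eqref{Monotone}, each class lies in a translate of $\{\sum_is_i|t_i|\le2C_2na^2\}$, whose volume is at most $\prod_i(Ca^2/s_i)$. Hence $S$ fills at most the fraction
\[
\prod_i\frac{CR_ia^2}{s_i^2t_i^*}=\prod_i\frac{C\Gamma\epsilon}{\eta_0^2}\langle\nu_i\rangle^{3d+1-q}
\]
of its box. The sum over all boxes of the volume times the maximal Gaussian density is at most $C^n$. Since $q\ge4d+2$, we may also sum over the $\nu_i$. This proves the first estimate.

\textbf{Step 4: irregular pairs.} We use induction on the scale, the case $r=r_1$ being clear by independence. A pair can be irregular for four reasons, and one of them applies to at least $n/4$ of the blocks. Children of separated blocks are separated. The probability is therefore at most $2^{n+1}\big((C\epsilon)^{n/4}+(Ce^{-8I})^{n/4}\big)\le e^{-In}$.
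\end{proof}

\subsection{Cutting the difference of two minimizers}
The exchange of competitors in the next proof is modeled on the crossing lemma of Aubry--Mather theory \cite{Ma}.

\begin{lemma}\label{LemCut}
Let $(Q,a)$ be regular, of scale $r>r_1$. If $Z$ and $Z'$ are admissible on $Q$ and $\Delta_Q(Z')\le a$, then $[Y(Z'-Z)]_{Q/3}\le\eta_0a$.
\end{lemma}

\begin{proof}
Write $r=K^jr_1$ and $s_i:=K^{-i}r$. We prove the lemma by induction on $j$, together with the following statement, which has the same hypotheses and includes $j=0$.
\begin{itemize}
\item[($*$)] There is an open set $U(Q)$ with $\frac15Q\subset U(Q)\subset\frac13Q$ such that, for each $0\le i\le j$, its boundary is covered by the cubes $\frac13\bar Q'$ of at most $(C_0K^{d-1})^i$ good blocks $Q'$ of scale $s_i$. On these blocks $Z$ is admissible and $\Delta_{Q'}(Z')\le C_1^ia$.
\end{itemize}
For $j=0$ take $U(Q)=\frac15Q$. At this scale Lemma~\ref{LemCacc}(b) shows that \eqref{Support} holds at $z(x)$ on $\frac78Q$. The difference $u'-u$ minimizes the integral of $W(z+\xi+v_1)-W(z)-\tau\cdot(\xi+v_1)-v_2\cdot\xi$. Lemma~\ref{LemCacc}(a) therefore gives
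\begin{equation}\label{Bottom}
\|Z'-Z\|_{L^2(Q/2)}\le C\Delta_Q(Z')\qquad\text{at scale }r_1 .
\end{equation}

Now let $j\ge1$. On every child both states are admissible, and $\Delta_{Q'}\le K^{q+d}a$.

\textbf{Step 1: a surface.} For either value of $a'$, the irregular children lie in seven cubes of side $Cr/K$. Hence there is a concentric cube $S$ with $\frac35Q\subset S\subset\frac23Q$ such that all children meeting $\partial S$ are regular at amplitude $K^{q+d}a$. Let $U$ be the union of $S$ and their sets $U(Q')$. These sets cover $\partial S$, so $\partial U\subset\bigcup\partial U(Q')$. Thus $\partial U$ has the coverings of ($*$) for $1\le i\le j$, with $\Delta_{Q'}\le CC_1^ia$.

\textbf{Step 2: the cost of cutting.} Put $w:=u'-u$, so that $\nabla w=z'-z-v_1$. For $1\le i\le j$ let $\varrho_i$ be a mollifier of radius $s_i/100$, and let $\varrho_{j+1}$ be the Dirac mass. Add a constant to $u'$ so that $w*\varrho_1$ vanishes at the center of $Q$. Let $\chi_i$ be a cutoff which equals $1$ near $\partial U$ and is supported within distance $s_i/100$ of it. Define
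\[
\psi:=\chi_0\,w*\varrho_1+\sum_{i=1}^j\chi_i\,w*(\varrho_{i+1}-\varrho_i).
\]
Then $\psi=w$ near $\partial U$, and $\psi$ vanishes on $\frac12Q$ and near $\partial Q$.

The $i$-th term is supported in a fraction $C(C_0/K)^i$ of $Q$, and its gradient is bounded by $CC_1^ia$. For $i=j$ the latter bound holds in mean square on each covering block, by \eqref{Bottom}. Since $C_0C_1^2/K\le\frac14$, we get $\|\nabla\psi\|_{L^2(Q)}\le Ca$. The decomposition $1_U=1_U*\varrho_1+\sum_i1_U*(\varrho_{i+1}-\varrho_i)$ gives in the same way
\[
|\mathcal R|\le Ca^2|Q|,\qquad\mathcal R:=\int_Uv_2\cdot(z'-z)-v_1\cdot(\tau'-\tau).
\]

Define $(\tilde u,\tilde u'):=(u+\psi/2,\,u'-\psi/2)$ outside $U$, and exchange the two components inside $U$. The components agree near $\partial U$, so $\tilde u\in u+H^1_0(Q)$ and $\tilde u'\in u'+H^1_0(Q)$. Let $\cE'$ be the energy with the shift $v$. Expanding the difference of the two integrands on $U$ gives
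\begin{align*}
\cE(\tilde u)+\cE'(\tilde u')&\le\cE(u+\psi/2)+\cE'(u'-\psi/2)+\mathcal R+C\int_Q|\nabla\psi|^2+|v|^2\\
&\le\cE(u)+\cE'(u')+Ca^2|Q| ,
\end{align*}
where the last step uses that $u$ and $u'$ are critical points. Since $\cE'(\tilde u')\ge\cE'(u')$, we conclude that
\begin{equation}\label{CutCost}
\cE(\tilde u)-\cE(u)\le C_2a^2|Q| ,
\end{equation}
with $C_2$ independent of all parameters chosen after $K$. Also $\tilde u=u'$ on $\frac12Q$. As $(Q,a)$ is not soft, $[Y(Z'-Z)]_{Q/3}\le\eta_0a$.

\textbf{Step 3: proof of ($*$).} By \eqref{Descent} we now have $\Delta_{Q'}\le C_1a$ for the children centered in $\frac3{10}Q$. Repeat Step~1 at amplitude $C_1a$, with $\frac15Q\subset S\subset\frac14Q$. The resulting set is $U(Q)$.
\end{proof}

\subsection{Absence of large avalanches}

\begin{proof}[Proof of Proposition~\ref{PropResponse}]
Let $r_*\sim\ell^{1/100}$ be a scale; then $r_*>r_1$. Let $\mathcal G$ be the event that every block of scale $r\in[r_*,\ell]$ is stable and satisfies $|Z|_Q\le\Omega_r/2$. It is overwhelming by Lemma~\ref{LemLarge} and \eqref{Tail}.

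For $r_*\le r<\ell$, let $B(Q,a)$ be the event that $\mathcal G$ holds and some admissible $Z'$ has $\Delta_Q(Z')\le a$ and $[Y(Z'-Z)]_{Q/3}>\eta a$. It is empty for $a\ge1$, because $C\Omega_{r_*}\le\eta$. Put $\Theta:=a(r/r_*)^{3d/4}$ and $\beta:=1/(100d)$. We claim that for separated blocks of scale $r$,
\begin{equation}\label{Avalanche}
\P\Big[\bigcap_{i=1}^nB(Q_i,a)\Big]\le\exp(-n\Theta^\beta).
\end{equation}
For $r\ge\ell^{0.99}$ and $a\ge\ell^{-2d/3}$ we have $\Theta\ge\ell^c$. So the proposition follows from \eqref{Avalanche} by a union bound over blocks and dyadic amplitudes.

Let $\Theta_0$ be a large constant. By Lemma~\ref{LemCut}, $B(Q,a)$ forces $(Q,a)$ to be irregular. Hence \eqref{Avalanche} holds for $\Theta\le\Theta_0$ by Lemma~\ref{LemSoft}, once $I\ge\Theta_0^\beta$. This includes the case $r=r_*$.

For $\Theta>\Theta_0$ we use induction on $r$. Let $X$ be the power of $K$ with $X\le\Theta^\beta<KX$. Since $a<1$, we have $r/X\ge r_*$. Consider the descendants $Q'$ of scale $r/X$ centered in $\frac34Q$. Let $p=\frac54$ and $k_*:=\lceil(q+d)\log_2X\rceil$, and let $J$ be a large constant. We show that $B(Q,a)$ implies one of the following $k_*+1$ alternatives.
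\begin{itemize}
\item[$(0)$] At least $J^{-p}X^d$ of the pairs $(Q',Ja)$ are irregular.
\item[$(k)$] $B(Q',2^ka)$ holds for at least $2^{-kp}X^d/k_*$ descendants, where $1\le k\le k_*$.
\end{itemize}
Suppose that none holds, and let $Z'$ be as in $B(Q,a)$. On $\mathcal G$ both states are admissible on all descendants, and $\Delta_{Q'}\le2^{k_*}a$. We apply Lemma~\ref{LemCZ} to $Z'-Z$ with $\rho\equiv r/X$.

If $\Delta_{Q^x}\le a$, then $y(x)\le Ca$. If $2^{k-1}a<\Delta_{Q^x}\le2^ka$, then $y(x)\le2\eta\Delta_{Q^x}$ unless $B(Q^x,2^ka)$ holds, and $y(x)\le C2^ka$ in any case. Since the alternatives $(k)$ fail, part (c) of the lemma gives $\|(Z'-Z)^*\|_{L^p(2Q/3)}\le Ca$.

The points of $\frac12Q$ where $\Delta_{Q^x}>Ja$ or $(Q^x,Ja)$ is irregular therefore have relative measure at most $CJ^{-p}$. At all other points $y\le\eta_0Ja$ by Lemma~\ref{LemCut}. Part (b) and H\"older's inequality give
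\[
[Y(Z'-Z)]_{Q/3}\le C(\eta_0J+J^{1-p})a\le\eta a,
\]
if we choose first $J$ and then $\eta_0$. This is a contradiction.

We now estimate the cost of each alternative per block, when it occurs in several separated blocks. By Lemma~\ref{LemSoft}, alternative $(0)$ costs a factor $2^{CX^d}\exp(-cIJ^{-p}X^d)\le\exp(-X^d)$ for large $I$.

Alternative $(k)$ provides $n_k:=\lceil c2^{-kp}X^d/k_*\rceil$ separated descendants, with parameter $\Theta_k=2^kX^{-3d/4}\Theta\ge\Theta^{1/2}$. By the induction hypothesis it costs a factor $(CX^d\exp(-\Theta_k^\beta))^{n_k}\le\exp(-n_k\Theta_k^\beta/2)$. Moreover
\[
n_k\Theta_k^\beta\ge(c2^{-kp}X^d/k_*)^{\beta/p}\Theta_k^\beta\ge cX^{d\beta/20}\Theta^\beta/k_* .
\]
So every alternative costs at most $\exp(-X^c\Theta^\beta)$ per block. At least $n/(k_*+1)$ blocks share an alternative. The left side of \eqref{Avalanche} is thus at most
\[
(k_*+1)2^n\exp\big(-nX^c\Theta^\beta/(k_*+1)\big),
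\]
which proves the claim for large $\Theta_0$.
\end{proof}

\section{Self-averaging of the response}

\begin{proof}[Proof of Lemma~\ref{LemAverage}]
Put $s:=Hr$, $R:=H^3r$ and $\kappa:=r_0^{d/2}\kappa_\ell^2\le H^{1/100}$. The letter $D$ denotes blocks of scale $s$. Pathwise estimates are understood on overwhelming events. Their complements are negligible, because the energy estimate bounds all moments below by powers of $\ell$. We write $\cA(x):=\cA_{1/3}(Q^x,\bb)$, where $Q^x$ has scale $r$.

\textbf{Step 1: probing with a local shift.} Fix $\xi\in\M$ with $t(R)/H\le|\xi|\le CT(R)$. Let $v_D:=\chi_D(\xi,\bb\xi)$, where $\chi_D$ is a cutoff between $D$ and $2D$. Note that $Y^\bb v_D=0$. We distribute $v_D$ over the $\zeta^k$ by a fixed partition of unity. Its Cameron--Martin norm $\varsigma$ satisfies
\[
\varsigma\le C|\xi|s^{d/2}\le H^{-1},\qquad\varsigma\,\Omega_s\le C\kappa|\xi| .
\]
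Let $Z^D$ be the corrector state for the noise $\zeta+v_D$. By the Cameron--Martin formula, overwhelming events remain overwhelming under this shift. So Proposition~\ref{PropResponse} also holds with base state $Z^D$. Likewise, since $C\Gamma|\xi|\le\Omega_s/2$, the pair $Z^D$ is an admissible state with shift $v_D$ on all blocks of scale $r$.

The pair $Z^D-Z-v_D$ is compatible on the torus, and its first component has mean zero. Let $N:=(Z^D-Z)^*$, with $\rho\equiv r$. Lemma~\ref{LemCZ}(b), Proposition~\ref{PropResponse} and absorption give
\begin{equation}\label{Probe}
\int_{\T_{K\ell}}N^p\le Cs^d|\xi|^p,\qquad p=2,4 .
\end{equation}
Here we used $\ell^{-2d/3}(\ell/s)^{d/2}\le|\xi|$. In particular $\Delta_{Q^x}(Z^D)\le CH^{d/4}|\xi|\le T(r)$, so the definition of $\cA$ applies to $Z^D$.

Let $k_D(x):=(1+\dist(x,D)/s)^{-d/3}$. The decay of the kernel of $\cK^\bb$ and H\"older's inequality give
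\begin{equation}\label{ProbeStrain}
[Z^D-Z-v_D]_D\le Cs^{-d}\int k_D^3\,\cA\,\big(\Delta_{Q^x}(Z^D)+t(r)\big)\le C|\xi|(\mathsf A_D+H^{-1}),
\end{equation}
where $\mathsf A_D^2:=s^{-d}\int k_D^4\cA^2$. This variable does not depend on $\xi$, and $\E\mathsf A_D^2\le C\mathsf a^2$.

\textbf{Step 2: Gaussian integration by parts.} Put
\[
X_D:=\langle Y^\bb Z^\circ\rangle_D,\qquad G_D:=X_D(\zeta+v_D)-X_D(\zeta)=\langle Y^\bb(Z^D-Z)\rangle_D .
\]
Then $|X_D|\le C\Omega_s$ and $|G_D|\le C|\xi|$. Let $\mathcal I_D$ be the Wiener integral of $v_D$. It is linear in $\xi$, so $\be\xi:=\E[\mathcal I_DX_D]$ defines a tensor, which does not depend on $D$. We claim that for every cube $V$ of side $Hs$,
\begin{equation}\label{LLN}
\Big\|\avg_{D\text{ centered in }V}G_D-\be\xi\Big\|_{L^2(\P)}\le H^{-1/5}|\xi| .
\end{equation}

The operator $\partial_DX:=X(\zeta-v_D)-X(\zeta)$ has the adjoint
\[
\partial_D^*X=X(\zeta+v_D)e^{-\mathcal I_D-\varsigma^2/2}-X(\zeta).
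\]
Expanding the exponential gives, in $L^2(\P)$,
\[
G_D=\partial_D^*X_D+\mathcal I_DX_D+O(\kappa|\xi|/H).
\]
Split the blocks into boundedly many families in which the cubes $3D$ are disjoint. Within a family, $\partial_D$ commutes with $\partial^*_{D'}$ for $D\ne D'$. This yields a finite-difference form of the Skorokhod isometry:
\[
\E\Big|\sum_D\partial_D^*X_D\Big|^2=\sum_D\E|\partial_D^*X_D|^2+\sum_{D\ne D'}\E[\partial_{D'}X_D\cdot\partial_DX_{D'}]\le CH^d\kappa^2|\xi|^2 .
\]
For the last step note that $\sum_D|\partial_{D'}X_D|^2\le C|\xi|^2$, by \eqref{Probe} for $-\xi$ and $p=2$.

It remains to average $\mathcal I_DX_D$. Let $\hat D$ be the block of scale $\sqrt Hs$ whose center is nearest to that of $D$. Let $Z'$ be the corrector state after resampling all variables that do not affect $\hat D$. The event $\mathcal G$ holds in both environments, so $\Delta_{\hat D}(Z')\le\Omega_{\sqrt Hs}$. Proposition~\ref{PropResponse} at scale $s$ and Lemma~\ref{LemCZ}(c) with $p=4$ give
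\[
[Z'-Z]_D\le CH^{d/8}\Omega_{\sqrt Hs}\le CH^{-d/8}\kappa_\ell\mu_s .
\]
Thus $\mathcal I_DX_D$ differs from $\mathcal I_D\E[X_D|\mathcal F_{\hat D}]$ by at most $C\kappa H^{-d/8}|\xi|$ in $L^2(\P)$. The latter variables have mean $\be\xi$, size $C\kappa|\xi|$ and range of dependence $C\sqrt Hs$. This proves \eqref{LLN}. Together with \eqref{ProbeStrain}, it also gives $|\be|\le C\mathsf a+H^{-c}$.

\textbf{Step 3: conclusion.} Let $Q$ have scale $R$, let $\Delta_Q(Z')\le T(R)$, and put $a:=\Delta_Q(Z')+t(R)$. Then $|Z'|_Q\le4\kappa_\ell^2\mu_R$. By \eqref{Stable}, $Z'$ has size at most $\Omega_{r'}/2$ on the descendants of scales $r'=r,s$. Proposition~\ref{PropResponse} and Lemma~\ref{LemCZ}(c), with $\rho\equiv r$, give
\[
\|(Z'-Z)^*\|_{L^4(2Q/3)}\le Ca .
\]
In particular $\Delta_{Q^x}\le CH^{3d/4}a\le T(r)$ on $\frac58Q$. By H\"older's inequality, the function $[Y^\bb(Z'-Z)]_{Q^x/3}$ has $L^{4/3}(\frac58Q)$ norm at most $Ca\mathsf A$, where $\mathsf A:=\|\cA\|_{L^2(Q)}$.

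Let $c':=1/(10md)$. Choose a deterministic net $\Xi$ in the range of Step~1 which approximates every $|\xi|\le CT(R)$ within $H^{-c'}(|\xi|+t(R))$. It needs at most $CH^{1/10}\log\ell$ points.

Tile space by cubes $V$ of side $R/H$. Apply Lemma~\ref{LemCZ}(a),(b) with $p=\frac43$, and approximate the field $\xi(x)$ on each $V$ by some $\xi_V\in\Xi$ with $|\xi_V|\le Ca$. Averaging over the cubes $V$ near $\frac12Q$ and the blocks $D$ centered in them, we get
\begin{equation}\label{Affine}
\avg_D[Z'-Z-(\xi_V,\bb\xi_V)]_D\le Ca(\mathsf A+H^{-c'}).
\end{equation}
Take $Z^D$ and $G_D$ with $\xi=\xi_V$, and decompose
\[
\langle Y^{\bb+\be}(Z'-Z)\rangle_D=\langle Y^\bb(Z'-Z^D)\rangle_D+(G_D-\be\xi_V)-\be\big(\langle z'-z\rangle_D-\xi_V\big).
\]
The shift $v_D$ is constant on $D$. So $Z'$ is an admissible state on $D$ for the noise $\zeta+v_D$ as well, and its shift has the same seminorm. By Proposition~\ref{PropResponse} with base state $Z^D$, the first term is at most $C\sqrt\eta[Z'-Z^D]_D+Ca/H$. We bound its average by \eqref{ProbeStrain} and \eqref{Affine}, and the average of the third term by \eqref{Affine}.

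A test function for $[\cdot]_{Q/2}$ may be replaced by a constant on each $V$, at a cost $Ca/H$. We arrive at
\[
\cA_{1/2}(Q,\bb+\be)\le C\sqrt\eta\Big(\mathsf A+\avg_D\mathsf A_D\Big)+CH^{-c}+C\avg_V\max_{\xi\in\Xi}\frac{|\avg_DG_D-\be\xi|}{|\xi|}.
\]
By \eqref{LLN}, the last term has $L^2(\P)$ norm at most $C(\#\Xi)^{1/2}H^{-1/5}\le H^{-c}$. Taking $L^2(\P)$ norms finishes the proof.
\end{proof}

\appendix
\section{Auxiliary results from regularity theory}

\begin{proof}[Proof of Lemma~\ref{LemCacc}]
(a) The Caccioppoli and higher integrability estimates for quasi-minimizers \cite[Chapter~6]{Gi} give the claim with $r^{-1}\|w-\fint w\|_{L^2}$ in place of $[\nabla w]_Q$. Their constants are polynomial in the inverse distance between the two cubes. On each intermediate cube we have the interpolation inequality
\[
r^{-1}\Big\|w-\fint w\Big\|_{L^2}\le t\|\nabla w\|_{L^2}+Ct^{1-q}[\nabla w]_Q\qquad(0<t<1).
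\]
The standard iteration over nested cubes absorbs the first term.

(b) By (a), $\nabla u$ is bounded in $L^2$ on unit cubes in terms of $B$. Let $P$ be a cube of side $s\le1$ centered at $x_0$. Put $\xi:=\fint_P\nabla u$, $e(P):=\|\nabla u-\xi\|_{L^2(P)}$ and $B_P:=|\xi|+e(P)+B$. As long as $\sigma B_P$ is small, (A3) and \eqref{NearLinear} give
\[
\nabla\cdot\ba(x_0)\nabla u=\nabla\cdot G\quad\text{in }P,\qquad\|G\|_{L^1(P)}\le CB_P(\sigma e(P)+s).
\]
By Lemma~\ref{LemCZ}(a) with $\bb=\ba(x_0)$, there is $\xi'$ with $|\xi'|\le CB_P$ and
\[
[\nabla u-\xi']_{2\theta P}\le C\theta e(P)+C_\theta\|G\|_{L^1(P)}.
\]
By \eqref{Support}, part (a) applies to $u-\xi'x$, with an inhomogeneity bounded by $CsB_P$. For a small fixed $\theta$ we obtain $e(\theta P)\le\frac12e(P)+CsB_P$.

We iterate from a small fixed $s$. The excesses are summable and $B_P$ stays below a constant $C(B)$. If $\sigma C(B)$ is small, the iteration never stops, and the claim follows at Lebesgue points.
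\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemLinear}]
For a scalar test function $\chi$, the symmetry of $\ba$ and $\ah$ gives
\[
\int\chi\,YZ\cdot\xi=\int\chi(\tau-\ba z)\cdot(\xi+\nabla\phi_\xi)-\int\chi\,\tau\cdot\nabla\phi_\xi+\int\chi\,z\cdot\big(\ba(\xi+\nabla\phi_\xi)-\ah\xi\big).
\]
Integrate by parts in the last two terms, using that $\tau-v_2$ and $\ba(\xi+\nabla\phi_\xi)$ are divergence-free and that $z-v_1$ is a gradient. Then apply \eqref{Linear} and Poincar\'e's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemCZ}]
We choose $\chi$ so that it varies only in the middle third of the layer between $\theta Q$ and $\theta'Q$.

(a) The operator $\cK^\bb$ is a Fourier multiplier of order zero, so it is bounded on $H^{-q}$. Put $Z_0:=Z-\cK^\bb(\chi Y^\bb Z)$. Then $Z_0-v$ is compatible and $[Z_0]_Q\le C(\theta'-\theta)^{-q}a$. Where $\chi=1$ we have $Z_0=(\xi,\bb\xi)$. There $\xi=v_1+\nabla\varphi$, with $\nabla\cdot\bb\nabla\varphi=\nabla\cdot(v_2-\bb v_1)$. Interior estimates for constant coefficients give the bound on $\xi$, and \eqref{Restrict} gives \eqref{Excess}.

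(b) Take a Whitney partition of unity on boundedly overlapping cubes $P_i$, whose sides $\rho_i$ are comparable to $\rho$ on $P_i$. We choose them so small that $2P_i\subset\frac13Q^x$ for all $x\in P_i$. Let $y_i:=\inf_{P_i}y$. Testing piece by piece gives the first estimate. For the second, write
\[
\chi Y^\bb Z=\sum_i(c_i1_{P_i}+B_i),\qquad\int B_i=0,\qquad|c_i|+[B_i]_{2P_i}\le Cy_i ,
\]
with $B_i$ supported in $P_i$. The function $\sum_ic_i1_{P_i}$ is handled by the Calder\'on--Zygmund and Hardy--Littlewood inequalities. For the other terms we claim
\begin{equation}\label{Atom}
(\cK^\bb B_i)^*(x)\le Cy_i\big(1+\dist(x,P_i)/\rho_i\big)^{-d-1}.
\end{equation}
Let $s\ge\rho(x)$. Since $\rho$ is Lipschitz, $\rho_i\le C(s+\dist(x,P_i))$. If $\dist(x,P_i)\ge Cs$, then \eqref{Atom} follows from the decay of the kernel and $\int B_i=0$. Otherwise $s\ge c(\rho_i+\dist(x,P_i))$. The adjoint of $\cK^\bb$ maps a test function on $Q_s(x)$ to a function that is bounded in $H^q$ at scale $s$. Pairing it with the mean-free $B_i$ gives the bound $Cy_i(\rho_i/s)^{d+1}$, which again implies \eqref{Atom}.

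For $\varphi\ge0$ with maximal function $\mathcal M\varphi$, \eqref{Atom} gives $\int\varphi\sum_i(\cK^\bb B_i)^*\le C\sum_iy_i\int_{P_i}\mathcal M\varphi$. Duality completes the proof.

(c) Let $\theta_0=\theta$ and $\theta_{i+1}=\theta_i+cK^{-i}<\theta'$. For $i\le n/3$, parts (a) and (b) give
\[
\|Z^*\|_{L^p(\theta_iQ)}\le CK^{Ci}a+C\|G\|_{L^p(\theta'Q)}+C\sqrt\eta\,\|Z^*\|_{L^p(\theta_{i+1}Q)}.
\]
We iterate this inequality. For small $\eta$ the series converges, and the remainder $(C\sqrt\eta)^{n/3}K^{(q+d)n}a$ is at most $a$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABKM} S.~Adams, S.~Buchholz, R.~Koteck\'y, and S.~M\"uller. Cauchy--Born rule from microscopic models with non-convex potentials. arXiv:1910.13564.
\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130, 1990.
\bibitem{AFK} S.~Armstrong, S.~Ferguson, and T.~Kuusi. Higher-order linearization and regularity in nonlinear homogenization. \emph{Arch. Ration. Mech. Anal.} 237, 2020.
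\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C. Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.
\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
\bibitem{AL} M.~Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem{BKK} J.~Ball, B.~Kirchheim, and J.~Kristensen. Regularity of quasiconvex envelopes. \emph{Calc. Var. PDE} 11, 2000.
\bibitem{BK} J.~Bricmont and A.~Kupiainen. Phase transition in the 3d random field Ising model. \emph{Comm. Math. Phys.} 116, 1988.
\bibitem{CG} N.~Clozeau and A.~Gloria. Quantitative nonlinear homogenization: control of oscillations. \emph{Arch. Ration. Mech. Anal.} 247, 2023.
\bibitem{CDKM} S.~Conti, G.~Dolzmann, B.~Kirchheim, and S.~M\"uller. Sufficient conditions for the validity of the Cauchy--Born rule close to $\SO(n)$. \emph{J. Eur. Math. Soc.} 8, 2006.
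\bibitem{Da} B.~Dacorogna. \emph{Direct methods in the calculus of variations}. Second edition, Springer, 2008.
\bibitem{DGO} M.~Duerinckx, A.~Gloria, and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.
\bibitem{FN} J.~Fischer and S.~Neukamm. Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems. \emph{Arch. Ration. Mech. Anal.} 242, 2021.
\bibitem{FT} G.~Friesecke and F.~Theil. Validity and failure of the Cauchy--Born hypothesis in a two-dimensional mass-spring lattice. \emph{J. Nonlinear Sci.} 12, 2002.
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88, 1983.
\bibitem{GMT} G.~Geymonat, S.~M\"uller, and N.~Triantafyllidis. Homogenization of nonlinearly elastic materials, microscopic bifurcation and macroscopic loss of rank-one convexity. \emph{Arch. Ration. Mech. Anal.} 122, 1993.
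\bibitem{Gi} E.~Giusti. \emph{Direct methods in the calculus of variations}. World Scientific, 2003.
\bibitem{GN} A.~Gloria and S.~Neukamm. Commutability of homogenization and linearization at identity in finite elasticity and applications. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28, 2011.
\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem{Ma} J.~Mather. Action minimizing invariant measures for positive definite Lagrangian systems. \emph{Math. Z.} 207, 1991.
\bibitem{MM} K.~Messaoudi and G.~Michaille. Stochastic homogenization of nonconvex integral functionals. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 28, 1994.
\bibitem{Mi} N.~Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. \emph{Comm. Math. Phys.} 177, 1996.
\bibitem{Mu} S.~M\"uller. Homogenization of nonconvex integral functionals and cellular elastic materials. \emph{Arch. Ration. Mech. Anal.} 99, 1987.
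\bibitem{NS1} S.~Neukamm and M.~Sch\"affner. Quantitative homogenization in nonlinear elasticity for small loads. \emph{Arch. Ration. Mech. Anal.} 230, 2018.
\bibitem{NS2} S.~Neukamm and M.~Sch\"affner. Lipschitz estimates and existence of correctors for nonlinearly elastic, periodic composites subject to small strains. \emph{Calc. Var. PDE} 58, 2019.
\bibitem{NSV} S.~Neukamm, M.~Sch\"affner, and M.~Varga. Quantitative stochastic homogenization of nonlinearly elastic, random laminates. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 42, 2025.
\end{thebibliography}

\end{document}
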